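\documentclass[twoside]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{example}[theorem]{\sc Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}

\newcommand{\id}{\mathrm{Id}}
\newcommand{\ot}{\otimes}
\newcommand{\ct}{\mathbin{\square}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\QQ}{\mathsf{Q}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\gl}{\mathfrak{g}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GK}{\operatorname{GKdim}}
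\newcommand{\Ver}{\mathsf{Ver}}

\begin{document}

\title[Structure of quasitriangular Hopf algebras]{A Cartier--Gabriel--Kostant theorem for quasitriangular Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the quasitriangular Hopf algebras of arbitrary dimension over an algebraically closed field in terms of the finite-dimensional ones. The $\Rr$-matrix of such a Hopf algebra $A$ is supported on a finite-dimensional Hopf subalgebra $B$. To $B$ one attaches a non-degenerate braided category $\Ee$ with an action of a finite supergroup. We prove that the quasitriangular Hopf algebras containing $(B,\Rr)$ correspond exactly to the extensions of this action to a formal supergroup, subject to a parity condition. The supermodules over $A$ are the equivariant objects of $\Ee$, and $A$ is Morita equivalent to a crossed product of a finite-dimensional superalgebra with a cocommutative Hopf superalgebra. For factorizable $B$ the result holds over any field and presents $A$ explicitly. As applications, we list the quasitriangular Hopf algebras with the $\Rr$-matrix of a small quantum group at a root of unity of large order, we answer a question of Ardizzoni, Bottegoni, Cigoli and Sciandra on protomodularity, and we show that in characteristic zero a finitely generated quasitriangular Hopf algebra of polynomial growth is noetherian and has integer Gelfand--Kirillov dimension.
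\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cocommutative Hopf algebras are the same thing as formal groups. Over an algebraically closed field of characteristic zero, the Cartier--Gabriel--Kostant theorem says that they are the smash products $U(\gl)\#\Bbbk\Gamma$. Our aim is to obtain the corresponding description of quasitriangular Hopf algebras, with no finiteness assumption. By a theorem of Radford \cite{Radford-min}, every quasitriangular Hopf algebra $(A,\Rr)$ has a finite-dimensional Hopf subalgebra $B$ with $\Rr\in B\ot B$. The problem is therefore to determine, for each finite-dimensional $(B,\Rr)$, the category $\QQ_B$ of all quasitriangular Hopf algebras containing it. Ardizzoni, Bottegoni, Cigoli and Sciandra \cite{ABCS} proved that $\QQ_B$ is protomodular, as is the category $\QQ_\Bbbk$ of cocommutative Hopf algebras, and asked whether the first fact is a consequence of the second.

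We determine $\QQ_B$ completely. Every $A$ in $\QQ_B$ has a quantum Frobenius map, that is, a canonical triangular quotient which a twist turns into a cocommutative Hopf superalgebra. Let $G_A$ be the corresponding formal supergroup. Removing $G_A$ from the category of $A$-supermodules leaves a non-degenerate braided category $\Ee$ of modules over a finite-dimensional algebra, and $\Ee$ depends only on $B$. Our main result, Theorem \ref{thm:main}, says that $A$ is determined by the action of $G_A\supseteq G_B$ on $\Ee$, and that every extension of the action of $G_B$ which satisfies a parity condition comes from some $A$. Thus the picture known for Lusztig's quantum groups at roots of unity \cite{Lusztig,AG,DEN} is valid for all quasitriangular Hopf algebras. The finite-dimensional Hopf algebra $B$ is an input of the theorem; we do not classify those.

Several ingredients have well-known finite counterparts. Finite-dimensional triangular Hopf algebras in characteristic zero were classified by Etingof and Gelaki \cite{EG}, by means of \cite{AEG} and Deligne's theorem \cite{Deligne}. The analogue of Deligne's theorem for finite categories in positive characteristic is a recent result of Coulembier and Flake \cite{CF}, see also \cite{OAI}. We use it only when the characteristic is positive and $B$ is not factorizable. The triangular quotient was studied in finite dimension by Natale \cite{Natale}. De-equivariantization is due to Brugui\`eres and M\"uger \cite{Bruguieres,Mueger}; see \cite{DGNO,BN} for finite groups and \cite{AG,DEN} for algebraic groups. In infinite dimension, Wu and Zhou \cite{WZ} showed that a factorizable quotient splits off. The theory of tensor categories cannot be applied to $A$ itself, because $A$ may have no non-trivial finite-dimensional module. A second obstacle is that a Hopf algebra need not be flat over a finite-dimensional Hopf subalgebra \cite{Skryabin-flat}.

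We now describe the contents. In Section \ref{sec:quot} we construct the cocommutative Hopf superalgebra $K_A$ of $G_A$ and prove that $A$ is faithfully flat over $B$ (Proposition \ref{pro:flat}). In Section \ref{sec:core} we introduce $\Ee$, show that it does not depend on $A$ (Proposition \ref{pro:core}), and recover the $A$-supermodules from it by descent. In Section \ref{sec:class} we encode $\Ee$ by an operad with finite-dimensional components. Its normalizer in an operad built from $A$ gives a strict model for the action of $G_A$ (Proposition \ref{pro:exact}), and this leads to the classification.

Section \ref{sec:app} contains the applications. For factorizable $B$ we describe $A$ explicitly (Theorem \ref{thm:fact}) and, in characteristic zero, find a basis of Poincar\'e--Birkhoff--Witt type made of twisted primitive and twisted grouplike elements (Corollary \ref{cor:PBW}). We then treat small quantum groups (Example \ref{ex:uq}), the semisimple case (Corollary \ref{cor:ss}), the question of \cite{ABCS} (Corollary \ref{cor:proto}) and growth (Corollary \ref{cor:growth}).

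\section{Results on the triangular quotient}\label{sec:quot}

Throughout, $(B,\Rr)$ is a finite-dimensional quasitriangular Hopf algebra over a field $\Bbbk$.

\begin{definition}
The objects of $\QQ_B$ are the Hopf algebras $A$ containing $B$ as a Hopf subalgebra and such that $(A,\Rr)$ is quasitriangular. Its morphisms are the Hopf algebra maps which restrict to the identity of $B$.
\end{definition}

This is the category $((B,\Rr)/\mathsf{QTrHopf})^{\mathrm{i}}$ of \cite{ABCS}. From now on $A$ is an object of $\QQ_B$, and any construction made for $A$ applies in particular to $A=B$. The antipode of $A$ is bijective. Hence, for an $A$-module $X$ and a $B$-module $Y$, the $A$-linear map
\begin{equation}\label{eq:proj}
A\ot_B(X\ot Y)\to X\ot(A\ot_BY),\qquad a\ot(x\ot y)\mapsto a_1x\ot(a_2\ot y),
\end{equation}
is bijective, with inverse $x\ot(a\ot y)\mapsto a_2\ot(S^{-1}(a_1)x\ot y)$.

\subsection{Transparent modules}
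An object $X$ of a braided category is \emph{transparent} if $c_{Y,X}c_{X,Y}=\id$ for all $Y$. An $A$-module is transparent if and only if it is annihilated by the elements $(\id\ot f)(\Rr_{21}\Rr-1\ot1)$ of $B$, where $f\in B^*$. Let $I_A$ be the ideal of $A$ generated by these elements, and set $\bar A:=A/I_A$. Transparent modules are closed under tensor products and, when finite-dimensional, under duals. Thus $I_B$ is a Hopf ideal, and so is $I_A=AI_BA$. The Hopf algebra $\bar A$ is triangular. We write $\pi:A\to\bar A$, $a\mapsto\bar a$, for the projection.

The second part of the next lemma adapts an argument of Schneider for normal Hopf subalgebras \cite{Schneider93}.

\begin{lemma}\label{lem:lambda}
The following statements hold.
\begin{itemize}
\item[$1)$] $I_A=AI_B$.
\item[$2)$] There is $\lambda\in B$ with $I_B\lambda=0$ such that the map $\bar A\to A$, $\bar a\mapsto a\lambda$, is injective for every $A$. In particular, $\bar B$ is a Hopf subalgebra of $\bar A$.
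\end{itemize}
\end{lemma}

\begin{proof}
1) Let $X$ be an $A$-module. By \eqref{eq:proj}, the $A$-module $X\ot(A\ot_B\bar B)$ is generated by the image of $X\ot\bar B$, on which $\Rr_{21}\Rr$ acts as the identity. Since the action of $\Rr_{21}\Rr$ is $A$-linear, the module $A\ot_B\bar B=A/AI_B$ is transparent. Hence $I_A\subseteq AI_B$.

2) Let $B'=\{b\in B\mid I_Bb=0\}$. This is the largest transparent submodule of $B$, and it is non-zero because it contains the left integrals. The $B$-linear map $(\id\ot\pi)\Delta:B'\to B\ot\bar B$ corresponds by duality to a $B$-linear map $B'\ot\bar B^\vee\to B$, where $\bar B^\vee$ is the appropriate dual of $\bar B$. The source of the latter is transparent, so its image lies in $B'$. This means that $(\id\ot\pi)\Delta(B')\subseteq B'\ot\bar B$. Therefore $B'$ is a non-zero Hopf module over $\bar B$, and it contains an element $\lambda\neq0$ with $(\id\ot\pi)\Delta(\lambda)=\lambda\ot1$.

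By 1), the map $\bar a\mapsto a\lambda$ is well defined. It is left $A$-linear and right $\bar A$-colinear, so its kernel is a Hopf submodule of $\bar A$. The kernel does not contain $1$, hence it is zero by the fundamental theorem of Hopf modules.
\end{proof}

\subsection{The cocommutative Hopf superalgebra of $A$}
For the rest of the paper we place ourselves in one of the following two cases, and we fix a commutative and cocommutative triangular Hopf algebra $V$ accordingly.
\begin{itemize}
\item[(a)] \emph{$\Bbbk$ is algebraically closed.} If $\operatorname{char}\Bbbk\neq2$, then $V$ is the group algebra of a group $\{1,u\}$ of order two, with $\Rr$-matrix $\frac12(1\ot1+1\ot u+u\ot1-u\ot u)$. If $\operatorname{char}\Bbbk=2$, then $V=\Bbbk[d]/(d^2)$, with $d$ primitive and $\Rr$-matrix $1\ot1+d\ot d$.
\item[(b)] \emph{$B$ is factorizable}, i.e.\ the elements $(\id\ot f)(\Rr_{21}\Rr)$ span $B$. Here $\Bbbk$ is arbitrary, $\bar B=\Bbbk$, and we take $V=\Bbbk$.
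\end{itemize}
Let $\Vv$ be the symmetric monoidal category of $V$-modules. The prefix ``super'' means ``in $\Vv$'', and an object is \emph{purely even} if $V$ acts trivially on it. In case (a), this is the usual terminology if $\operatorname{char}\Bbbk\ne2$, while for $\operatorname{char}\Bbbk=2$ the finite-dimensional objects of $\Vv$ form the category $\Ver_4^+$ of \cite{BEO}. In case (b), the prefix can be ignored.

We regard $A$ as purely even and write ${}_A\Vv$ for the braided category of left $A$-supermodules. Morphisms are $V$-linear, whereas $\Hom$ and $\End$ denote the superspaces of all maps with the indicated linearity. Formulas written with elements stand for identities between morphisms of $\Vv$, the symmetry being understood whenever two symbols are exchanged.

\begin{proposition}\label{pro:twist}
There are a twist $J\in\bar B\ot\bar B$ and a morphism of triangular Hopf algebras $V\to\bar B^J$.
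\end{proposition}

\begin{proof}
Only case (a) needs a proof. Let $\mathcal S$ be the finite symmetric tensor category of finite-dimensional $\bar B$-modules. We claim that there is a symmetric tensor functor $\mathcal S\to\Vv$. In characteristic zero this is Deligne's theorem \cite{Deligne}.

In characteristic $p$, every finite symmetric tensor category has a symmetric tensor functor to some $\Ver_{p^n}$ \cite[Theorem B]{CF}. The image of $\mathcal S$ is a tensor subcategory whose objects have integer Frobenius--Perron dimension, by \cite[Corollary 6.2.5]{EGNO}. The tensor subcategories of $\Ver_{p^n}$ are $\mathsf{Vec}$, $\mathsf{sVec}$ (for odd $p$), and $\Ver_{p^m}$, $\Ver_{p^m}^+$ with $m\le n$ \cite[Corollary 4.61]{BEO}. Now $\Ver_4$ has an object of dimension $\sqrt2$, and $\Ver_{p^m}^+$ has an object of irrational dimension $1+2\cos(2\pi/p^m)$ if $p^m\geq5$. Since $\Ver_2=\mathsf{Vec}$ and $\Ver_3=\mathsf{sVec}$, the image is $\mathsf{Vec}$, $\mathsf{sVec}$ or $\Ver_4^+$. This proves the claim.

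We conclude as in \cite{EG}. The composite $\mathcal S\to\Vv\to\mathsf{Vec}$ is a fibre functor, so it is given by a twist $J$ \cite[\S5.14]{EGNO}. By Tannaka reconstruction, the functor $\mathcal S\to\Vv$ is then restriction along a morphism of triangular Hopf algebras $V\to\bar B^J$.
\end{proof}

We fix $J$ and $V\to\bar B^J$ once and for all. By Lemma \ref{lem:lambda}, they serve for every $\bar A$.

\begin{proposition}\label{pro:K}
There are a cocommutative Hopf superalgebra $K_A$, with underlying algebra $\bar A$, and a symmetric monoidal equivalence ${}_{\bar A}\Vv\simeq{}_{K_A}\Vv$. The equivalence commutes with tensoring by superspaces and with restriction along morphisms of $\QQ_B$. Moreover, $\bar A$ is flat as a right $\bar B$-module.
\end{proposition}

\begin{proof}
Consider the functor ${}_{\bar A}\Vv\to\Vv$ which keeps the underlying vector space and lets $V$ act through $V\to V\ot V\to\bar A\ot V$. It is the composite of twisting by $J$, of restriction along $V\to\bar A^J$, and of the tensor product functor from $V\ot V$-modules to $\Vv$. All three are symmetric monoidal. Reconstruction in $\Vv$ identifies ${}_{\bar A}\Vv$ with the supermodules over a cocommutative Hopf superalgebra $K_A$, whose underlying superalgebra is $\bar A$ with the adjoint action of $V$. This is Majid's transmutation of $\bar A^J$ relative to $V$ \cite[\S9.4]{Majid}; see \cite[\S3]{AEG} for explicit formulas in the usual super case. The stated compatibilities are clear from the construction. In particular, the bosonization $K_A\#V$ is isomorphic to $\bar A\ot V$ as an algebra, naturally in $A$.

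In case (b) the last assertion is trivial. In case (a), let $\Lambda$ be a finite-dimensional commutative superalgebra. The ideal generated by $V^+\cdot\Lambda$ is nilpotent and has a commutative quotient. (In characteristic two, the elements $dx$ are central and have square zero.) Dually, $K_A$ is pointed and its grouplike elements are $V$-invariant. Hence $K_A\#V$ is a pointed Hopf algebra, and it is free over its Hopf subalgebra $K_B\#V$ by \cite{Radford-free}. So $\bar A\ot V$ is free over $\bar B\ot V$, and $\bar A$ is flat over $\bar B$.
\end{proof}

\subsection{Faithful flatness}

\begin{proposition}\label{pro:flat}
$A$ is faithfully flat as a right $B$-module.
\end{proposition}

\begin{proof}
Choose $b\in B$ such that $\bar b$ is a non-zero left integral of $\bar B$. By Lemma \ref{lem:lambda}, $t:=b\lambda$ is a non-zero left integral of $B$. Let $a\in A$ satisfy $at=0$. Then $\bar a\bar b=0$ by the same lemma. As $\bar A$ is flat over $\bar B$, the embedding $\Bbbk\to\bar B$, $1\mapsto\bar b$, induces an embedding $\bar A\ot_{\bar B}\Bbbk\to\bar A$. Hence $\bar a\ot1=0$, and so $\varepsilon(a)=0$. It follows that there is $f\in A^*$ with $f(at)=\varepsilon(a)$ for all $a\in A$.

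The algebra $A^*$ is a left $B$-module algebra via $(b'\cdot f')(a)=f'(ab')$, and $t\cdot f$ is its unit. Therefore the $B$-linear maps
\[
A^*\to B\ot A^*,\ f'\mapsto t\ot f',\qquad B\ot A^*\to A^*,\ b'\ot f'\mapsto(b'\cdot f)f',
\]
compose to the identity. The module $B\ot A^*$ is free, so $A^*$ is projective. Since $B$ is Frobenius, $A^*$ is injective, which means that $A$ is flat. Finally, $B$ is self-injective, hence a direct summand of the right $B$-module $A$.
\end{proof}

\section{Results on the de-equivariantized category}\label{sec:core}

\subsection{Formal supergroups}
Let $\Lambda$ range over the finite-dimensional commutative superalgebras. A cocommutative Hopf superalgebra $K$ defines a functor $G$ which sends $\Lambda$ to the group of $V$-invariant grouplike elements of $K\ot\Lambda$. We call such functors \emph{formal supergroups}. Since a supercoalgebra is the union of its finite-dimensional subcoalgebras, $K\mapsto G$ is an equivalence onto the category of group-valued functors that preserve finite limits, exactly as in \cite[Chapters I and II]{Demazure}. Actions of $G$ are the same as $K$-supermodules, and natural maps from $G$ to a superspace $X$ are the same as morphisms $K\to X$. We write $g\in G$ for $g\in G(\Lambda)$, with $\Lambda$ arbitrary, and leave the extension of scalars to $\Lambda$ implicit.

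Let $G_A$ be the formal supergroup of $K_A$. Let $P_A\in{}_A\Vv$ be the transparent object which corresponds to the left regular $K_A$-module under Proposition \ref{pro:K}. It is a cocommutative coalgebra in ${}_A\Vv$, and $K_A$ acts on it from the right by $A$-linear maps. The automorphisms of the left $K_A$-module coalgebra $K_A$ are the right multiplications by grouplike elements. Letting $g$ act as right multiplication by $g^{-1}$, we thus identify
\[
G_A=\text{the automorphism functor of the coalgebra }P_A\text{ in }{}_A\Vv .
\]
Moreover, $P_B$ is a subcoalgebra of $P_A$ in ${}_B\Vv$, and Lemma \ref{lem:lambda} gives
\begin{equation}\label{eq:indP}
A\ot_BP_B=\bar A\ot_{\bar B}P_B\cong P_A.
\end{equation}

\subsection{The category $\Ee$}
Let $\Ee_A$ be the category of right $P_A$-comodules in ${}_A\Vv$, with coactions denoted by $\rho$, and set $\Ee:=\Ee_B$. The tensor product of $Y,Y'\in\Ee_A$ carries two coactions, and their equalizer is the cotensor product $Y\ct Y'$. Since $P_A$ is transparent and cocommutative, the braiding of ${}_A\Vv$ restricts to cotensor products and makes $(\Ee_A,\ct,P_A)$ a braided monoidal category. This is dual to the familiar construction for modules over a commutative algebra \cite{Pareigis}. The forgetful functor $\Ee_A\to{}_A\Vv$ has the right adjoint $X\mapsto X\ot P_A$, which is braided and strong monoidal.

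We call the objects $X\ot P_B$ of $\Ee$ with $X\in\Vv$ \emph{trivial}. The second part of the next lemma is what we mean by saying that $\Ee$ is non-degenerate.

\begin{lemma}\label{lem:E}
The following statements hold.
\begin{itemize}
\item[$1)$] $\Ee$ is the category of modules over a finite-dimensional algebra, and $\ct$ preserves colimits in each variable.
\item[$2)$] $\End_\Ee(P_B)=\Bbbk$, and every transparent object of $\Ee$ is trivial.
\end{itemize}
\end{lemma}

\begin{proof}
1) The coalgebra $P_B$ is a finite-dimensional module coalgebra over $B\ot V$. So $\Ee$ is the category of modules over a smash product of $P_B^*$ and $B\ot V$. No non-zero proper subcoalgebra of $K_B$ is a left ideal, hence $P_B^*$ has no non-zero proper $B\ot V$-stable ideal. By Skryabin's theorem \cite[Theorem 4.2]{Skryabin}, if a finite-dimensional Hopf algebra acts on a finite-dimensional algebra with no such ideal, then all equivariant modules are projective over that algebra. Applying this to $Y^*$, we see that each finite-dimensional $Y\in\Ee$ is a coflat $P_B$-comodule. The same follows for all $Y$ by passing to directed unions. Thus $\ct$ is exact, and it clearly preserves direct sums.

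2) We have $\End_\Ee(P_B)=\Hom_B(P_B,\Bbbk)=\Hom_{K_B}(K_B,\Bbbk)=\Bbbk$. Let $Y$ be transparent in $\Ee$. The isomorphisms $Y\ct(X\ot P_B)\cong Y\ot X$ show that $Y$ is transparent in ${}_B\Vv$. It is then a Hopf module over $K_B$, so it is trivial.
\end{proof}

The next two results are variants of the structure theorems for relative Hopf modules of Takeuchi \cite{Takeuchi} and Schneider \cite{Schneider90}.

\begin{proposition}\label{pro:core}
The functor $\Omega:\Ee_A\to\Ee$, $\Omega(Y)=\rho^{-1}(Y\ot P_B)$, is a braided monoidal equivalence with quasi-inverse $A\ot_B(-)$.
\end{proposition}

\begin{proof}
For $Y\in\Ee$, the module $A\ot_BY$ has the coaction $a\ot y\mapsto(a_1\ot y_0)\ot a_2y_1$. This defines a left adjoint of $\Omega$, which is exact and conservative by Proposition \ref{pro:flat}. We have $\Omega(X\ot P_A)=X\ot P_B$, and the counit at $X\ot P_A$ is invertible by \eqref{eq:proj} and \eqref{eq:indP}. Every object of $\Ee_A$ is the kernel of a morphism between objects of this form, and both functors are left exact. Hence the counit is always invertible. By a triangle identity and conservativity, so is the unit.

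Finally, $\Omega(P_A)=P_B$. The two coactions agree on $Y\ct Y'$, so $\Omega(Y\ct Y')=\Omega(Y)\ct\Omega(Y')$ as subspaces of $Y\ot Y'$. On both sides the braiding is induced by $\Rr$.
\end{proof}

\subsection{Descent}
A \emph{$G_A$-object} is an object $Y$ of $\Ee_A$ with an action of $G_A$ by $A$-linear maps $g_Y$ such that $\rho\, g_Y=(g_Y\ot g)\rho$.

\begin{proposition}\label{pro:descent}
The functor $X\mapsto X\ot P_A$ is an equivalence from ${}_A\Vv$ to the category of $G_A$-objects.
\end{proposition}

\begin{proof}
Write $K=K_A$ and $P=P_A$. A $G_A$-object $Y$ is a right $K$-module with $\rho(yh)=y_0h_1\ot y_1h_2$. Set $Y_K=Y/YK^+$. Clearly $(X\ot P)_K=X$.

The map $P\ot K\to P\ot P$, $p\ot h\mapsto p_1\ot p_2h$, is invertible, because it corresponds under Proposition \ref{pro:K} to the Galois map of $K$. Cotensoring with $Y$, we obtain the isomorphism
\[
Y\ot K\to Y\ot P,\qquad y\ot h\mapsto y_0\ot y_1h .
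\]
It turns the action $(y\ot h)h'=yh'_1\ot S(h'_2)h$ into the action of $K$ on the first factor of $Y\ot P$. Dividing by these two actions, we see that the natural morphism of $G_A$-objects $Y=Y\ot_KK\to Y_K\ot P$ is invertible.
\end{proof}

\section{The classification}\label{sec:class}

By Proposition \ref{pro:core}, $G_A$ acts on $\Ee$, but only up to coherent isomorphisms. We now replace this action by a strict one of a larger supergroup.

\subsection{The crossed module attached to $B$}
In case (a), let $W$ be the direct sum of the indecomposable projective objects of $\Ee$, one from each isomorphism class. In case (b), where $\Ee$ is the category of $B$-modules, let $W=B$. In both cases $W$ is a finite-dimensional projective generator of $\Ee$. It is also a projective generator of ${}_B\Vv$, since $X\mapsto X\ot P_B$ is exact and faithful. Set
\[
\Oo(r):=\Hom_\Ee(W,W^{\square r})\quad(r\geq0),\qquad L:=\Oo(1).
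\]
These finite-dimensional superspaces form an operad $\Oo$, with compositions $m\circ_im'=(\id\ct m'\ct\id)m$, where $m'$ acts on the $i$-th factor.

We identify $\Ee$ with the category of right $L$-supermodules by means of $\Hom_\Ee(W,-)$. With this identification, the map
\begin{equation}\label{eq:tensor}
\begin{gathered}
(Y_1\ot\cdots\ot Y_r)\ot_{L^{\ot r}}\Oo(r)\to Y_1\ct\cdots\ct Y_r,\\
y_1\ot\cdots\ot y_r\ot m\mapsto m(y_1,\dots,y_r):=(y_1\ct\cdots\ct y_r)m,
\end{gathered}
\end{equation}
is an isomorphism. Indeed, both sides preserve colimits in each variable, and they agree when all $Y_i$ equal $W$. In particular, $\Oo(r)$ is spanned by composites of elements of $\Oo(2)$ for $r\geq2$.

\begin{definition}
Let $T(\Lambda)$ be the group of automorphisms $t$ of the $\Lambda$-linear operad $\Oo\ot\Lambda$ such that $t(c_{W,W}m)=c_{W,W}t(m)$ for $m\in\Oo(2)$. Let $U(\Lambda)$ be the group of $V$-invariant units of $L\ot\Lambda$. Define $\partial:U\to T$ by $\partial(v)(m)=v^{\square r}mv^{-1}$ for $m\in\Oo(r)$.
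\end{definition}

Then $\partial$ is a crossed module. Allowing arbitrary commutative superalgebras $\Lambda$, we see that $U$ and $T$ come from affine algebraic supergroups, $T$ being closed in $\prod_{r\leq2}GL(\Oo(r))$. This is a version of the crossed modules used in \cite{Davydov} and \cite[\S3.1]{DEN} to describe tensor autoequivalences.

\subsection{The normalizer}
Let $W_A:=A\ot_BW$. It is a finitely generated projective generator both of $\Ee_A$ and of ${}_A\Vv$. The superspaces $\Oo_A(r):=\Hom_A(W_A,W_A^{\ot r})$ form an operad. By Proposition \ref{pro:core},
\[
\Oo(r)=\Hom_{\Ee_A}(W_A,W_A^{\square r})\subseteq\Oo_A(r)
\]
is the suboperad of those maps which are colinear for each of the $r$ coactions on $W_A^{\ot r}$. For $r=0$ we have $\Oo(0)=\Oo_A(0)$, where $e:W_A\to\Bbbk$ corresponds to $\hat e:=(e\ot\id)\rho:W_A\to P_A$.

\begin{definition}
Let $N_A$ be the functor of $A$-linear automorphisms $\varphi$ of $W_A$ such that $\varphi^{\ot r}\Oo(r)\varphi^{-1}=\Oo(r)$ for all $r$. Define $\tau_A:N_A\to T$ by $\tau_A(\varphi)(m)=\varphi^{\ot r}m\varphi^{-1}$.
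\end{definition}

The functor $N_A$ is defined by equations inside the functor of units of $\End_A(W_A)$. Hence it preserves finite limits and is a formal supergroup. We have $U\subseteq N_B\subseteq N_A$, and $\tau_A$ restricts to $\tau_B$ and to $\partial$. A morphism $A\to A'$ in $\QQ_B$ induces an operad map $\Oo_A\to\Oo_{A'}$ which is the identity on $\Oo$, hence a homomorphism $N_A\to N_{A'}$ under $N_B$ and over $T$.

\begin{proposition}\label{pro:exact}
An $A$-linear automorphism $\varphi$ of $W_A$ lies in $N_A$ if and only if
\begin{equation}\label{eq:semi}
\rho\,\varphi=(\varphi\ot g)\rho
\end{equation}
for some $g\in G_A$. This $g$ is unique, and $\varphi\mapsto g$ gives an exact sequence
\[
1\to U(\Lambda)\to N_A(\Lambda)\to G_A(\Lambda)\to1\qquad\text{for every }\Lambda.
\]
\end{proposition}

\begin{proof}
If \eqref{eq:semi} holds, then conjugation by $\varphi^{\pm1}$ preserves colinearity, so $\varphi\in N_A$. Setting $t=\tau_A(\varphi)$, we also get
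\begin{equation}\label{eq:g}
g\,\hat e=\widehat{t(e)}\,\varphi\qquad(e\in\Oo(0)).
\end{equation}
Since $W_A$ is a projective generator of $\Ee_A$, the map $\Oo(0)\ot_LW_A\to P_A$, $e\ot w\mapsto\hat e(w)$, is an isomorphism. Thus \eqref{eq:g} determines $g$.

Conversely, let $\varphi\in N_A$ and $t=\tau_A(\varphi)$. The map $t\ot\varphi$ is well defined on $\Oo(0)\ot_LW_A$, so it gives an $A$-linear automorphism $g$ of $P_A$ satisfying \eqref{eq:g}. For $m\in\Oo(2)$ and $e\in\Oo(0)$ we have $(\id\ot\hat e)m=\rho\,(m\circ_2e)$, because $\rho$ is the inverse of $\id\ot\varepsilon:W_A\ct P_A\to W_A$. Therefore
\begin{align*}
\rho\,\varphi\,(m\circ_2e)&=\rho\,(t(m)\circ_2t(e))\,\varphi=(\id\ot\widehat{t(e)})\,t(m)\,\varphi=(\varphi\ot\widehat{t(e)}\varphi)\,m\\
&\overset{\eqref{eq:g}}{=}(\varphi\ot g)(\id\ot\hat e)\,m=(\varphi\ot g)\,\rho\,(m\circ_2e).
\end{align*}
By \eqref{eq:tensor}, applied to $W\ct P_B\cong W$, the elements $m\circ_2e$ span $L$. Hence \eqref{eq:semi} holds. It follows that
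\[
\Delta g\hat e=(\widehat{t(e)}\ot\id)\rho\,\varphi=(g\hat e\ot g)\rho=(g\ot g)\Delta\hat e,\qquad\varepsilon g\hat e=t(e)\varphi=\varepsilon\hat e,
\]
so that $g\in G_A$. The kernel of $\varphi\mapsto g$ consists of the colinear automorphisms of $W_A$, that is, it equals $U$.

It remains to lift a given $g\in G_A(\Lambda)$. We may assume that $\Lambda$ is local, with residue field $\Bbbk'$. Replacing each coaction $\rho$ by $(\id\ot g)\rho$ defines an autoequivalence $g_*$ of the category of $\Lambda$-modules in $\Ee_A$, which is the category of $L\ot\Lambda$-supermodules. A lift of $g$ is the same as an isomorphism $g_*(W_A\ot\Lambda)\to W_A\ot\Lambda$. Both objects are finitely generated and projective, and the maximal ideal of $\Lambda$ is nilpotent. So it suffices to treat the case $\Lambda=\Bbbk'$.

In case (a) we have $\Bbbk'=\Bbbk$. Then $g_*$ permutes the classes of indecomposable projective objects, and so it fixes the class of $W_A$. In case (b), $g_*$ is a monoidal autoequivalence of the category of modules over $H=B\ot\Bbbk'$. Let $q=\dim B$, $X=g_*H$ and $X'=g_*^{-1}H$. From $H\ot H\cong H^{q}$ we get $X\ot X\cong X^q$, whence $\dim X=q$, and likewise $\dim X'=q$. Applying $g_*$ to $H\ot X'\cong H^q$ gives $X\ot H\cong X^q$. But $X\ot H\cong H^q$, so $X\cong H$ by the Krull--Schmidt theorem.
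\end{proof}

Let $Z$ be the formal group of $V$, regarded as a purely even Hopf superalgebra. It acts naturally on all superspaces, compatibly with tensor products. We call this the \emph{parity action}; in the usual super case it is generated by the parity involution. The parity action on $W$ defines a homomorphism $z:Z\to N_B$. Conjugation by $z$ is the parity action on $\End_A(W_A)$, and hence on $N_A$.

\subsection{Data and equivariant objects}

\begin{definition}\label{def:datum}
A \emph{$B$-datum} is a formal supergroup $N$ containing $N_B$, together with a homomorphism $\tau:N\to T$ extending $\tau_B$, such that:
\begin{itemize}
\item[(D1)] $nvn^{-1}=\tau(n)(v)$ for $n\in N$ and $v\in U$;
\item[(D2)] the functor $G:\Lambda\mapsto N(\Lambda)/U(\Lambda)$ is a formal supergroup;
\item[(D3)] conjugation by $z:Z\to N$ is the parity action on $N$.
\end{itemize}
With the homomorphisms under $N_B$ and over $T$, the $B$-data form a category $\DD_B$.
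\end{definition}

By the previous subsection, $A\mapsto(N_A,\tau_A)$ is a functor $\QQ_B\to\DD_B$.

Given a $B$-datum, write $m^n:=\tau(n)^{-1}(m)$. Let $\Ee^N$ be the category of right $L$-supermodules $Y$ with a right action of $N$ such that $(yl)\cdot n=(y\cdot n)l^n$ and $y\cdot v=yv$, for $l\in L$, $n\in N$ and $v\in U$. We call such an action an \emph{$N$-structure}. If $Y_1,\dots,Y_r$ have $N$-structures, where $r\geq0$, then by \eqref{eq:tensor} the formula
\begin{equation}\label{eq:diag}
m(y_1,\dots,y_r)\cdot n:=m^n(y_1\cdot n,\dots,y_r\cdot n)
\end{equation}
defines an $N$-structure on $Y_1\ct\cdots\ct Y_r$. Since $\tau(n)$ respects the compositions of $\Oo$, iterating \eqref{eq:diag} gives \eqref{eq:diag} again. Hence the associativity and unit constraints are equivariant. So is the braiding, since $\tau(n)$ commutes with $c_{W,W}$. Thus $\Ee^N$ is a braided monoidal category.

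\begin{remark}
The strict action of $N$ on $\Ee$ is trivialized on $U$, so it descends to an action of $G=N/U$, and $\Ee^N$ is the equivariantization of $\Ee$ by $G$. This way of encoding actions is Noohi's notion of butterfly \cite{Noohi}. A $B$-datum is thus a formal supergroup $G\supseteq G_B$ with an extension to $G$ of the action of $G_B$ on $\Ee$, subject to the parity condition (D3).
\end{remark}

Let $L\rtimes N$ be the superalgebra generated by $L$ and by the Hopf superalgebra of $N$, subject to $n^{-1}ln=l^n$ and to the identification of $U\subseteq N$ with the units of $L$. Then $\Ee^N$ is the category of right $L\rtimes N$-supermodules.

\begin{lemma}\label{lem:crossed}
Let $(N,\tau)$ be a $B$-datum and let $K$ be the Hopf superalgebra of $G=N/U$. There is a natural section $s:G\to N$ with $s(1)=1$ and $s(G_B)\subseteq N_B$. The induced map $K\ot L\to L\rtimes N$, $h\ot l\mapsto s(h)l$, is bijective. In particular, $L\rtimes N_B\to L\rtimes N$ is injective.
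\end{lemma}

\begin{proof}
Since $G_B\to G$ is injective, so is $K_B\to K$: by Nakayama's lemma, an epimorphism of finite-dimensional commutative superalgebras is surjective. We construct $s$ by Zorn's lemma on larger and larger subcoalgebras of $K$. Suppose that $s$ is defined on $C$, and let $C'$ be a finite-dimensional subcoalgebra. By the definition of $G$, there is a section on $C'$. On $C\cap C'$ the two sections differ by a point of $U$. This point extends to $C'$, because $W$ is projective and units lift along surjections of finite-dimensional algebras. After correcting the second section, we can glue the two to a section on $C+C'$. We start with $C=\Bbbk1$ and $C'=K_B$, working in $N_B$ for this first step.

The forgetful functor $\Ee^N\to\Ee$ has the right adjoint $Y\mapsto\Hom_L(L\rtimes N,Y)$. Another right adjoint sends $Y$ to the superspace of natural maps $f:N\to Y$ such that $f(nv)=f(n)v$ for $v\in U$, with the actions
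\[
(f\cdot n')(n)=f(n'n),\qquad(fl)(n)=f(n)l^n .
\]
Indeed, this is an object of $\Ee^N$ by (D1), and evaluation at $1$ is the counit of the adjunction. Composition with $s$ identifies this superspace with $\Hom(K,Y)=\Hom_L(K\ot L,Y)$. Thus the $L$-linear map $K\ot L\to L\rtimes N$ becomes invertible under $\Hom_L(-,Y)$ for every $Y$, so it is invertible.
\end{proof}

Let $\sigma(g,g')=s(gg')^{-1}s(g)s(g')\in U$ and $l\triangleleft g=l^{s(g)}$. In terms of $h,h'\in K$, we get
\begin{equation}\label{eq:crossed}
s(h)s(h')=s(h_1h'_1)\,\sigma(h_2,h'_2),\qquad l\,s(h)=s(h_1)\,(l\triangleleft h_2).
\end{equation}
So $L\rtimes N$ is a crossed product of $L$ with $K$, with normalized invertible cocycle $\sigma$.

\begin{proposition}\label{pro:equiv}
Let $N_A$ act on $F_A(X):=\Hom_A(W_A,X)=\Hom_B(W,X)$ by composition. Then $F_A:{}_A\Vv\to\Ee^{N_A}$ is a braided monoidal equivalence, and $L\rtimes N_A\cong\End_A(W_A)$.
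\end{proposition}

\begin{proof}
The underlying functor to $\Ee$ is $X\mapsto X\ot P_B$, which is braided and strong monoidal. Its monoidal constraint sends $m(y_1,\dots,y_r)$ to $(y_1\ot\cdots\ot y_r)m$. This is equivariant, since $m\varphi=\varphi^{\ot r}m^\varphi$ for $\varphi\in N_A$.

A $G_A$-object $M$ gives an $N_A$-structure on $Y=\Hom_{\Ee_A}(W_A,M)$ by $y\cdot\varphi=g_M^{-1}y\varphi$, where $g$ is the image of $\varphi$ in $G_A$. Conversely, given an $N_A$-structure on $Y$, the formula $y\ot w\mapsto y\cdot\varphi^{-1}\ot\varphi(w)$ defines an action of $N_A$ on $M=Y\ot_LW_A$ which is trivial on $U$. By Proposition \ref{pro:exact}, it makes $M$ a $G_A$-object. These two constructions are mutually inverse, and the first one sends $X\ot P_A$ to $F_A(X)$. Hence $F_A$ is an equivalence by Proposition \ref{pro:descent}.

By Morita theory, $F_A$ is also an equivalence onto the right $\End_A(W_A)$-supermodules. So restriction along $L\rtimes N_A\to\End_A(W_A)$ is an equivalence, and this map is an isomorphism.
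\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $(B,\Rr)$ be a finite-dimensional quasitriangular Hopf algebra. Assume that $\Bbbk$ is algebraically closed or that $B$ is factorizable. Then $A\mapsto(N_A,\tau_A)$ is an equivalence of categories
\[
\QQ_B\simeq\DD_B .
\]
For every $A$ in $\QQ_B$, the following statements hold.
\begin{itemize}
\item[$1)$] $N_A/U$ is the formal supergroup of the cocommutative Hopf superalgebra $K_A$.
\item[$2)$] The braided category of $A$-supermodules is equivalent to the equivariantization $\Ee^{N_A}$.
\item[$3)$] $A$ is Morita equivalent to the crossed product $L\rtimes N_A$ of the finite-dimensional superalgebra $L$ with $K_A$.
\end{itemize}
\end{theorem}

\begin{proof}
The three statements follow from Propositions \ref{pro:exact} and \ref{pro:equiv} and Lemma \ref{lem:crossed}. Let $(N,\tau)$ be a $B$-datum. In Steps 1--4 we construct a Hopf algebra having this datum.

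\emph{Step 1: the algebra.} By Lemma \ref{lem:crossed} and Proposition \ref{pro:equiv}, the superalgebra $E:=L\rtimes N$ contains $E_B:=L\rtimes N_B=\End_B(W)$. The $E_B$-module $F_B(B)$ is a finitely generated projective generator with endomorphism superalgebra $B^{\mathrm{op}}$. Hence
\[
A:=\End_E\bigl(F_B(B)\ot_{E_B}E\bigr)^{\mathrm{op}}
\]
is a superalgebra containing $B$. By Morita theory, it has the following property.
\begin{itemize}
\item[$(*)$] For $X\in{}_B\Vv$, extending the action of $B$ on $X$ to $A$ is the same as extending the $N_B$-structure of $F_B(X)$ to an $N$-structure. This gives an equivalence ${}_A\Vv\simeq\Ee^N$, and $\End_A(A\ot_BW)=E$.
\end{itemize}
We check that $A$ is purely even. Let $X\in{}_A\Vv$ and $\zeta\in Z$. The parity action of $\zeta$ on $X$ is $B$-linear, and its image under $F_B$ is $y\mapsto\zeta(y)\cdot z(\zeta)$. This map commutes with $N$, since (D3) gives
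\[
\zeta(y\cdot n)\cdot z(\zeta)=\zeta(y)\cdot\zeta(n)z(\zeta)=\zeta(y)\cdot z(\zeta)n .
\]
So $\zeta$ acts $A$-linearly on $X$. Taking $X=A$, we get $\zeta(a)=a\zeta(1)=a$.

\emph{Step 2: the comultiplication and the $\Rr$-matrix.} The restriction functor $\Ee^N\to\Ee^{N_B}$ is braided and strict monoidal. By $(*)$ and Proposition \ref{pro:equiv} for $B$, the action of $B$ on a tensor product of $A$-supermodules extends naturally to $A$, and so does its action on $\Bbbk$. The usual associativity and unit constraints are $A$-linear, as is the braiding defined by $\Rr$. By Tannaka reconstruction, $\Delta(a):=a\cdot(1\ot1)\in A\ot A$ makes $A$ a bialgebra which contains $B$ as a subbialgebra, and $(A,\Rr)$ is quasitriangular.

\emph{Step 3: the antipode.} A bialgebra has an antipode if the forgetful functor on its modules preserves left and right internal Homs \cite[Theorem 3.6 and \S5]{BLV}. Since $B$ is a Hopf algebra with bijective antipode, it suffices to show that $\Ee^N\to\Ee^{N_B}$ preserves internal Homs. This functor is braided, so one side is enough.

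Let $Y,Y'\in\Ee^N$. In $\Ee$ we have $(-)\ct Y=(-)\ot_LM$ for the $L$-bimodule $M=W\ct Y$. Hence the internal Hom from $Y$ to $Y'$ in $\Ee$ is $\Hom_L(M,Y')$. Let $N$ act on $M$ by $m(\id_W,y)\cdot n=m^n(\id_W,y\cdot n)$. Then $(l\mu l')\cdot n=l^n(\mu\cdot n)l'^{\,n}$ and $\mu\cdot v=v^{-1}\mu v$, for $\mu\in M$ and $v\in U$. It follows that
\[
(f\cdot n)(\mu):=f(\mu\cdot n^{-1})\cdot n
\]
is an $N$-structure on $\Hom_L(M,Y')$. For $X\in\Ee^N$, an $L$-linear map $X\ot_LM\to Y'$ is equivariant if and only if its adjoint $X\to\Hom_L(M,Y')$ is. So we have found the internal Hom in $\Ee^N$. The same description holds for $N_B$, which proves the claim. Thus $A$ is an object of $\QQ_B$.

\emph{Step 4: the datum of $A$.} Let $j(n)$ be the image of $n\in N$ in $E=\End_A(W_A)$. Formula \eqref{eq:diag} with $y_i=\id_{W_A}$ reads $m\,j(n)=j(n)^{\ot r}m^n$. Hence $j(n)\in N_A$ and $\tau_A(j(n))=\tau(n)$, so $j:N\to N_A$ is a morphism of $B$-data. By $(*)$ and Proposition \ref{pro:equiv}, restriction along $j$ is an equivalence $\Ee^{N_A}\to\Ee^N$.

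Since $\End_\Ee(P_B)=\Bbbk$, an $N$-structure on a trivial object $X\ot P_B$ is the same as an action of $N/U$ on $X=\Hom_\Ee(P_B,X\ot P_B)$. The same holds for $N_A$. Therefore restriction along $N/U\to N_A/U$ is an equivalence between the categories of representations. So the corresponding map of Hopf superalgebras is an isomorphism. As $j$ is the identity on $U$, it is an isomorphism as well.

\emph{Step 5: morphisms.} By Morita theory, the algebra maps $f:A\to A'$ under $B$ correspond bijectively to the superalgebra maps $\End_A(W_A)\to\End_{A'}(W_{A'})$ under $\End_B(W)$. By Proposition \ref{pro:equiv}, such a map is determined by its restriction to $N_A$. Hence our functor is faithful. A morphism of data $N_A\to N_{A'}$ induces a map $L\rtimes N_A\to L\rtimes N_{A'}$, and so an algebra map $f$ under $B$. Restriction along $f$ corresponds to the strict monoidal functor $\Ee^{N_{A'}}\to\Ee^{N_A}$, so it preserves the module structures on tensor products and on $\Bbbk$. Thus $f$ is a morphism of $\QQ_B$, and it induces the given morphism of data.
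\end{proof}

Every quasitriangular Hopf algebra belongs to some $\QQ_B$ by \cite{Radford-min}. Over an algebraically closed field, Theorem \ref{thm:main} therefore accounts for all of them.

\section{Examples and applications}\label{sec:app}

\subsection{The factorizable case}
In case (b) we have $W_A=A$, $K_A=A/AB^+$ and $N_B=U$, and (D3) is void. Evaluation at $1$ identifies $\Oo(r)\subseteq\Oo_A(r)$ with $B^{\ot r}\subseteq A^{\ot r}$. A point $t$ of $T$ is determined by the algebra automorphism $\alpha=t|_{\Oo(1)}$ of $B$ and by the unit $\mathcal F=t(1\ot1)$ of $B\ot B$. The pairs $(\alpha,\mathcal F)$ which occur are those satisfying
\begin{gather*}
\Delta(\alpha(b))\,\mathcal F=\mathcal F\,(\alpha\ot\alpha)\Delta(b),\qquad
(\Delta\ot\id)(\mathcal F)\,\mathcal F_{12}=(\id\ot\Delta)(\mathcal F)\,\mathcal F_{23},\\
\Rr\,\mathcal F=\mathcal F_{21}\,(\alpha\ot\alpha)(\Rr).
\end{gather*}
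Up to a scalar in $\mathcal F$, they are the twisted automorphisms of $B$, in the sense of Davydov \cite{Davydov}, which preserve $\Rr$. We let a unit $g$ of $A$ act on $W_A$ as right multiplication by $g^{-1}$. Then $U$ becomes the group $B^\times$ of units of $B$, with $\partial(b)=(\operatorname{Ad}b,\Delta(b)(b\ot b)^{-1})$, and
\[
N_A=\{g\in A^\times\mid gBg^{-1}=B,\ \Delta(g)\in(B\ot B)(g\ot g)\}.
\]
Since $\End_A(W_A)=A^{\mathrm{op}}$, Theorem \ref{thm:main} takes the following form.

\begin{theorem}\label{thm:fact}
Let $B$ be factorizable, over any field. Then $\QQ_B$ is equivalent to the category of extensions of formal groups $1\to B^\times\to N\to G\to1$, exact on points, with a homomorphism $N\to T$, $n\mapsto(\alpha_n,\mathcal F_n)$, which extends $\partial$ and satisfies $nbn^{-1}=\alpha_n(b)$ for $b\in B^\times$. The corresponding Hopf algebra is generated by $B$ and $N$, amalgamated along $B^\times$, with
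\[
nbn^{-1}=\alpha_n(b),\qquad\Delta(n)=\mathcal F_n(n\ot n)\qquad(b\in B,\ n\in N).
\]
As an algebra, it is a crossed product of $B$ with the cocommutative Hopf algebra $A/AB^+$ of $G$.
\end{theorem}

For the rest of this subsection, $B$ is factorizable and $\Bbbk$ is algebraically closed of characteristic zero.

\begin{corollary}\label{cor:PBW}
Write $A/AB^+=U(\gl)\#\Bbbk\Gamma$. An ordered basis of $\gl$ lifts to elements $x_i\in A$, and each $\gamma\in\Gamma$ lifts to a unit $g_\gamma\in A$, such that
\begin{gather*}
[x_i,B]\subseteq B,\qquad\Delta(x_i)-x_i\ot1-1\ot x_i\in B\ot B,\\
g_\gamma Bg_\gamma^{-1}=B,\qquad\Delta(g_\gamma)\in(B\ot B)(g_\gamma\ot g_\gamma).
\end{gather*}
The monomials $x_{i_1}\cdots x_{i_r}g_\gamma$ with $i_1\leq\dots\leq i_r$ form a basis of $A$ as a right $B$-module.
\end{corollary}

\begin{proof}
Let $s$ be as in Lemma \ref{lem:crossed}, and let $(\xi_i)$ be the basis of $\gl$. Set $g_\gamma=s(\gamma)$ and $x_i=s(\xi_i)$. The displayed conditions say that $g_\gamma\in N_A(\Bbbk)$ and $1+\epsilon x_i\in N_A(\Bbbk[\epsilon]/(\epsilon^2))$. By \eqref{eq:crossed}, the element $x_{i_1}\cdots x_{i_r}g_\gamma$ equals $s(\xi_{i_1}\cdots\xi_{i_r}\gamma)$ up to terms of lower degree in $\gl$. The claim now follows from Lemma \ref{lem:crossed} and the Poincar\'e--Birkhoff--Witt theorem.
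\end{proof}

Every braided autoequivalence of the category of $B$-modules preserves the regular module, as we saw in Proposition \ref{pro:exact}. Hence the algebraic group $T/\partial U$ is the group $\Aut^{\mathrm{br}}(B)$ of isomorphism classes of such autoequivalences, cf.\ \cite[\S3.1]{DEN}.

\begin{corollary}\label{cor:slice}
Assume that $B$ has no central grouplike element other than $1$, and set $\mathbf A=\Aut^{\mathrm{br}}(B)$. Then $\QQ_B$ is equivalent to the slice category of cocommutative Hopf algebras over $U(\operatorname{Lie}\mathbf A)\#\Bbbk\mathbf A(\Bbbk)$. In particular, $\QQ_B$ has a terminal object.
\end{corollary}

\begin{proof}
The kernel of $\partial$ is the algebraic group of central grouplike elements. It is reduced, hence trivial. The map $T\to\mathbf A$ is smooth and surjective, so $1\to U\to T\to\mathbf A\to1$ is exact on $\Lambda$-points. A $B$-datum therefore induces a homomorphism $G\to\mathbf A$, and $N\cong G\times_{\mathbf A}T$. Conversely, this pullback is a $B$-datum for every formal group $G$ over $\mathbf A$.
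\end{proof}

\begin{example}\label{ex:uq}
Let $\gl$ be a simple Lie algebra and let $q$ be a root of unity of odd order $\ell$, prime to the determinant of the Cartan matrix, and to $3$ in type $G_2$. The small quantum group $B=\mathfrak u_q(\gl)$ is factorizable and has no non-trivial central grouplike element. Davydov, Etingof and Nikshych \cite{DEN} proved that $\Aut^{\mathrm{br}}(B)\cong\Aut(\gl)$ if $\ell$ is large enough; for $\mathfrak{sl}_n$ the condition $\ell>n$ suffices. For such $\ell$, Corollary \ref{cor:slice} lists all quasitriangular Hopf algebras containing $(\mathfrak u_q(\gl),\Rr)$. They correspond to a group $\Gamma$ acting on a Lie algebra $\mathfrak h$, together with a homomorphism $\Gamma\to\Aut(\gl)$ and a $\Gamma$-equivariant Lie algebra map $\mathfrak h\to\gl$. There is no restriction on $\Gamma$ or $\mathfrak h$. The choice $\Gamma=1$, $\mathfrak h=\gl$ with the identity map is the situation of Lusztig's quantum Frobenius map \cite{Lusztig}.
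\end{example}

\begin{corollary}\label{cor:ss}
If $B$ is semisimple, then $A$ has a cocommutative Hopf subalgebra $C$ which commutes with $B$ and is such that $A$ is a finitely generated module over $BC$.
\end{corollary}

\begin{proof}
The group $\Aut^{\mathrm{br}}(B)$ is finite by Ocneanu rigidity \cite[Theorem 2.31]{ENO}. Thus $\partial$ is a smooth surjection onto the identity component $T^\circ$, and $\tau_A^{-1}(T^\circ)=U\ker\tau_A$. The points of $\ker\tau_A$ are grouplike and commute with $B$. So the image $C$ of the Hopf algebra of $\ker\tau_A$ is a cocommutative Hopf subalgebra of $A$ commuting with $B$. Choose $g_1,\dots,g_r\in N_A(\Bbbk)$ representing the image of $N_A(\Bbbk)$ in the finite group $T/T^\circ$. For local $\Lambda$, every point of $N_A(\Lambda)$ lies in some $U(\ker\tau_A)g_i$. Hence $A=\sum_iBCg_i$ by Theorem \ref{thm:fact}.
\end{proof}

\subsection{Protomodularity}
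We return to the hypotheses of Theorem \ref{thm:main}. If $B$ is minimal, then $\QQ_B$ is the essential fibre at $B$ of the coreflector studied in \cite{ABCS}. The final remark of that paper asks whether the protomodularity of the cocommutative fibre implies that of the others. This is so for factorizable $B$ over any field. Over an algebraically closed field it is so for every $B$, provided that superalgebras are allowed.

\begin{corollary}\label{cor:proto}
The category $\QQ_B$ has all pullbacks, and the functor $A\mapsto K_A$ to cocommutative Hopf superalgebras preserves pullbacks and reflects isomorphisms. Hence the protomodularity of $\QQ_B$ follows from that of cocommutative Hopf superalgebras, and from that of cocommutative Hopf algebras if $B$ is factorizable.
\end{corollary}

\begin{proof}
Let $N_1\to N_3\leftarrow N_2$ be morphisms of $B$-data, and set $G_i=N_i/U$. Both morphisms are the identity on $U$. Hence $N_1\times_{N_3}N_2$ is an extension of $G_1\times_{G_3}G_2$ by $U$. It is therefore a $B$-datum, and it is the pullback in $\DD_B$. For the same reason, a morphism of data which induces an isomorphism of the quotients by $U$ is an isomorphism. Finally, protomodularity says that the pullback functors between categories of split epimorphisms reflect isomorphisms. This property is inherited along any conservative functor which preserves pullbacks, cf.\ \cite[\S3.1]{BB}.
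\end{proof}

\subsection{Growth}
Let $\Bbbk$ be algebraically closed of characteristic zero and let $A$ be any quasitriangular Hopf algebra. By Kostant's theorem \cite[Theorem 3.3]{Kostant}, $K_A=U(\gl)\#\Bbbk\Gamma$ for a Lie superalgebra $\gl=\gl_0\oplus\gl_1$ and a group $\Gamma$. Recall that a finitely generated group has polynomial growth if and only if it is virtually nilpotent \cite{Gromov}, and that its degree of growth $d(\Gamma)$ is then an integer \cite[Chapter 11]{KL}.

\begin{corollary}\label{cor:growth}
Let $A$ be finitely generated as an algebra. Then $\GK A$ is finite if and only if $\gl$ is finite-dimensional and $\Gamma$ is virtually nilpotent. In this case $\GK A=\dim\gl_0+d(\Gamma)$, and $A$ is noetherian.
\end{corollary}

\begin{proof}
The Gelfand--Kirillov dimension and the noetherian property are Morita invariant, so we may work with $E=L\rtimes N_A$. By \eqref{eq:crossed}, we have $s(C)L\cdot s(C')L\subseteq s(CC')L$ for subcoalgebras $C,C'$ of $K_A$. Since $\dim s(C)L=\dim C\dim L$, it follows that $\GK A\leq\GK K_A$. Equality holds because $K_A$ is a quotient algebra of $A$.

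The algebra $K_A$ is generated by a finite symmetric set $\Sigma\subseteq\Gamma$ and a finite-dimensional superspace $\mathfrak v\subseteq\gl$. Then $\gl$ is the smallest subspace containing $\mathfrak v$ and stable under $\operatorname{Ad}\Sigma$ and $\operatorname{ad}\mathfrak v$. If $\dim\gl=\infty$, we can thus find linearly independent homogeneous elements $\xi_1,\xi_2,\dots$ of $\gl$, with $\xi_i$ of degree at most $2i$ in the generators. The $2^r$ ordered products of distinct elements among $\xi_1,\dots,\xi_r$ are linearly independent and have degree at most $r(r+1)$. Hence $\GK K_A=\infty$. If $\dim\gl<\infty$, then $\Gamma$ preserves the standard filtration of $U(\gl)$, so the growth of $K_A$ is $r^{\dim\gl_0}$ times that of $\Gamma$. This proves the assertions on $\GK A$.

Assume that $\GK A$ is finite. By \eqref{eq:crossed}, the subalgebra $E_1=s(U(\gl))L$ has a filtration with associated graded algebra $S(\gl)\ot L$, so it is noetherian. Moreover, $E=\bigoplus_{\gamma\in\Gamma}s(U(\gl)\gamma)L$ is graded by $\Gamma$ and has the unit $s(\gamma)$ in degree $\gamma$. Thus $E$ is a crossed product of $E_1$ with a polycyclic-by-finite group, and it is noetherian by \cite[Theorem 1.5.12]{MR}.
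\end{proof}

\end{document}
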